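\documentclass[envcountsect,envcountsame]{llncs}
\usepackage{amsmath,amssymb,enumerate}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\uncut}{uncut}
\DeclareMathOperator{\mwc}{mwc}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}

\title{On Hardness of Approximating\\ the Crossing Number of a Knot}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The crossing number of a knot is the least number of crossings in any of its
diagrams. De Mesmay, Schaefer and Sedgwick proved that the exact crossing
number is NP-hard to compute for links with many components, and asked about
knots. We prove that, for some constant $\varepsilon_0>0$, it is NP-hard to
approximate the crossing number of a knot within the factor
$1+\varepsilon_0$. To our knowledge, no such bound was known even for links.
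The reduction starts from a version of the PCP theorem for graphs of bounded
queue number, which we also prove.
\end{abstract}

\section{Introduction}

Since the work of Tait, knots have been tabulated by their {\em crossing
number} $c(K)$, the minimum number of crossings in a diagram of~$K$. No
general method of determining it is known that is much better than exhaustive
search; see Lackenby's survey~\cite{L17}. It is therefore natural to ask
whether one can at least come close to the minimum. The exact and the
approximate problem are as follows.

\medskip
\noindent{\sc Knot Crossing Number}
\smallskip

\noindent{\bf Input:} A diagram of a knot $K$, and an integer $k$.\\
\noindent{\bf Question:} Is $c(K)\le k$?
\medskip

\noindent{\sc $\varepsilon$-Gap Knot Crossing Number}
\smallskip

\noindent{\bf Input:} As above, with the promise that $c(K)\le k$ or
$c(K)>(1+\varepsilon)k$.\\
\noindent{\bf Question:} Is $c(K)\le k$?
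\medskip

The closest earlier work is by de Mesmay, Schaefer and Sedgwick~\cite{dMSS}.
They proved NP-hardness of the exact problem for links with an unbounded
number of components, and asked about the complexity for one component. Their
reduction gives no constant gap, since almost all of its crossings belong to
a fixed framework. For graphs, Cabello~\cite{Cab} obtained a constant gap by
encoding a three-terminal cut problem in a drawing with a heavy frame.

Two obstacles prevent a direct use of Cabello's reduction. First, the cycles
of a graph in space are linked with one another, so the sides of a small cut
usually cannot be pulled apart by an isotopy. Second, the lower bounds
of~\cite{dMSS} rest on linking numbers, which a single component does not
have. We overcome both.

\begin{theorem}\label{thm:main}
There is a constant $\varepsilon_0>0$ such that {\sc $\varepsilon_0$-Gap Knot
Crossing Number} is NP-hard. In particular, the crossing number of a knot has
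no polynomial-time approximation scheme unless $\mathrm P=\mathrm{NP}$.
\end{theorem}

Our reduction has parallels with the work of Hlin\v{e}n\'y and Salazar~\cite{HS} on
the joint crossing number. They turn an anchoring constraint into a small
piece of topology which every solution has to accommodate, and they control
the solutions by edges of very different thickness. Their upper bound respects
a prescribed topological type, while their lower bound disregards it.
Our anchors are figure-eight knot exteriors in place of
handles, and we use so many of them that most can be located in an arbitrary
diagram, although together they add a negligible fraction of the crossings.

Section~\ref{sec:basic} fixes the notation and states the results we quote.
Section~\ref{sec:anchored} develops anchored knots, which remove the second
obstacle. Section~\ref{sec:book} removes the first one for graphs embedded in
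a book with three pages. In Section~\ref{sec:pcp} we show that cuts remain
hard to approximate in such graphs, and finish the proof.
Section~\ref{sec:concl} contains final remarks.

\section{Basic Concepts}\label{sec:basic}

All topological objects are piecewise linear. Graphs may have parallel edges
but no loops. We write $\uncut(G)$ for the least number of monochromatic edges
in a $2$-colouring of $V(G)$. For an edge-weighted graph $H$ with three
terminals, $\mwc(H)$ is the least weight of an edge set whose removal
separates the terminals pairwise. Equivalently, it is the least weight of
bichromatic edges in a $3$-colouring giving the terminals distinct colours.

A graph is {\em$d$-monotone} if it is given with a linear order of its
vertices, an orientation, and a partition of its edges into $d$ classes, each
of which is the graph of a strictly increasing partial map. We quote three
theorems.

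\begin{theorem}[Bourgain and Yehudayoff~\cite{BY}]\label{thm:BY}
There are constants $d_0$ and $c_0\in(0,1]$ such that for every $n$ one can
construct, in time polynomial in $n$, a $d_0$-monotone graph on
$\{1,\dots,n\}$ in which at least $c_0|X|$ edges leave each set $X$ of at most
$n/2$ vertices.
\end{theorem}

\begin{theorem}[PCP theorem~\cite{ALMSS,AS}]\label{thm:PCP}
For some $\delta_0>0$, it is NP-hard to distinguish satisfiable $3$-CNF
formulas from those in which every assignment violates at least a
$\delta_0$ fraction of the clauses.
\end{theorem}

\begin{theorem}[assignment testers~\cite{BGHSV,Din}]\label{thm:tester}
There are constants $q_0$ and $\delta_1>0$ and a polynomial-time algorithm
that turns a Boolean circuit into a list of tests, each reading at most $q_0$
bits of the input word and of an auxiliary word, with the following
properties. For an accepted input, some auxiliary word passes all the tests.
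For an input at relative Hamming distance at least $1/24$ from all accepted
inputs, every auxiliary word fails at least a $\delta_1$ fraction of them.
\end{theorem}

We also use the following standard facts; see~\cite{Mat,Rol,Thu}. A closed
incompressible surface without sphere components in a triangulated knot
exterior is isotopic to a normal surface. A normal surface cuts each
tetrahedron into {\em pieces}, all but at most six of which are {\em prisms}
lying between two parallel normal discs. The figure-eight knot is hyperbolic.
The double cover of $S^3$ branched over a knot is a rational homology sphere.

A {\em weighted link} $L$ has at least two components $L_a$, with positive
integer weights $w_a$ of total $w$. It comes with a connected graph $\Lambda$
on its components such that $\lk(L_a,L_b)\ne0$ whenever $ab\in E(\Lambda)$. A
{\em shadow} of $L$ is a family of closed curves $\sigma_a$ in general position
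in $S^2$, possibly self-crossing, such that $\sigma_a\cap\sigma_b\ne\emptyset$
whenever $ab\in E(\Lambda)$. Its {\em cost} is
$\sum w_aw_b\,|\sigma_a\cap\sigma_b|$, summed over unordered pairs $a\ne b$.
Let $\sh(L)$ be the minimum cost of a shadow. Note that two curves of a shadow
which meet cross at least twice.

\section{Anchored Knots}\label{sec:anchored}

Let $L$ be a weighted link and $t$ a large integer, and put
$$N=t^5,\qquad M=t^4,\qquad \ell=t^2.$$
Choose disjoint annuli with cores $L_a$, and thicken them to disjoint solid
tori $V_a$. An {\em anchored knot} $K$ over $L$ is built as follows.
\begin{enumerate}[(K1)]
\item Draw in the annulus of $L_a$ a spiral with turns $1,\dots,Nw_a$, and
join its end to its beginning across the other turns. This gives a closed
curve $J_a\subset V_a$, drawn with fewer than $Nw_a$ crossings.
\item For $s=1,\dots,Nw_a-1$, let the turns $s$ and $s+1$ pass through a
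{\em box}. The boxes lie in a short stretch of the annulus and follow one
another, in the order of $s$, in the direction of travel. Each box contains a
row of $M$ disjoint balls in $V_a$, called {\em anchors}. In each anchor the
two strands run in parallel through a tube tied in a figure-eight knot, which
takes $16$ crossings.
\item The {\em free arc} of $J_a$ leads from the last box on the last turn to
the first box on the first turn. For each edge $ab$ of a spanning tree of
$\Lambda$, join the free arcs of $J_a$ and $J_b$ by a band avoiding the
anchors. The resulting band sum is the knot $K$.
\end{enumerate}
Thus $K$ passes through the tube of an anchor $A\subset V_a$ twice, in the
same direction. Let $K_A$ be the subarc of the spiral between these two
passages. It meets no anchor of another box and, when closed up inside $A$, it
is homologous in $V_a$ to~$L_a$.

\begin{theorem}\label{thm:transfer}
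There is an absolute constant $C\ge1$ with the following property. Let
$\kappa$ be a positive integer, let $t\ge100C(\kappa+1)^2w^2$, and let $K$ be
an anchored knot over $L$. If $c(K)\le\kappa N^2$, then $\sh(L)\le\kappa$.
\end{theorem}

We first locate the anchors in an arbitrary diagram. Removing the open tube
from an anchor $A$ leaves a figure-eight knot exterior $X_A$. Its complement
is a solid torus in which $K$ has winding number two. Hence $\partial X_A$ is
incompressible in the exterior of $K$, and $K$ is nontrivial.

Let $D$ be a diagram of $K$. View $S^3$ as $S^2\times\RR$ with two poles
added, so that $K$ projects to $D$. The dual of $D$ divides $S^2$ into
quadrilaterals, one for each crossing. The {\em column} of a crossing is the
closure of the part of $S^3$ over its quadrilateral. The {\em support} of a
curve is the set of crossings whose columns it meets. The idea of avoiding the
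prisms in the next proof is taken from Lackenby~\cite{L09}.

\begin{lemma}\label{lem:short}
After an ambient isotopy fixing $K$, the interior of each $X_A$ contains a
simple closed curve $\beta_A$ which is nonzero in $H_1(X_A;\ZZ_2)$ and avoids
the poles and the vertical lines over the corners of the quadrilaterals.
Moreover, each crossing of $D$ is in the support of at most $C$ of these
curves, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
The knot meets every column in the same standard tangle. So its exterior has a
triangulation in which each column is a subcomplex with at most $C_0$
tetrahedra, for an absolute constant $C_0$, and the vertical lines over the
corners lie in the $1$-skeleton. Make the union of the tori $\partial X_A$
normal, and put $C=6C_0$. It suffices to find in each $X=X_A$ a curve of
nonzero class which avoids the prisms and the $1$-skeleton.

The pieces in $X$ form a cell decomposition of $X$. Let $\xi$ be a set of
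interior $2$-cells representing the nonzero element of
$H_2(X,\partial X;\ZZ_2)$. Consider the graph whose nodes are the non-prism
pieces in $X$ and whose edges are the $2$-cells between two such pieces. A
cycle of this graph with an odd number of edges in $\xi$ gives the required
curve. Suppose that there is none. Then the edges in $\xi$ form a cut of the
graph. By adding the boundaries of the pieces on one side of this cut, we may
assume that every cell of $\xi$ is a lateral rectangle of a prism.

Such a rectangle has two opposite sides in $\partial X$. Its other two sides
are interior $1$-cells, and each interior $1$-cell lies in an even number of
cells of $\xi$. Hence $\xi$ decomposes into cyclic chains of rectangles, each
of which is a properly embedded annulus or M\"obius band. One of them is
nonzero in $H_2(X,\partial X;\ZZ_2)$. As $H_2(X;\ZZ_2)=0$, its boundary is
nonzero in $H_1(\partial X;\ZZ_2)$.

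If it is an annulus, then exactly one of its boundary curves is essential in
$\partial X$, because disjoint essential curves in a torus are parallel. This
curve is null-homotopic in $X$, contrary to incompressibility. If it is a
M\"obius band, then its boundary is a primitive element of $\pi_1(\partial X)$
which is a square in $\pi_1(X)$. This is impossible as well: $X$ is
hyperbolic, and a square root of a parabolic element fixes the same point at
infinity, so it lies in the same peripheral subgroup.
\qed\end{proof}

Next we describe a cover in which $K$ splits into many components. Let $\beta$
be a link whose components $\beta_i$, $i\in I$, lie in the interiors of
disjoint balls $B_i$. Let $Q$ be $S^3$ with these interiors removed. The group
$\pi_1(S^3-\beta)$ is the free product of the knot groups
$\pi_i=\pi_1(B_i-\beta_i)$. Mapping each $\pi_i$ onto $\ZZ_2$ gives a
homomorphism $\psi$ onto a free product of copies of $\ZZ_2$. Let
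$\Sigma\to S^3$ be the cover branched over $\beta$ that corresponds
to~$\ker\psi$.

The manifold $\Sigma$ consists of copies of $Q$, called {\em chambers}, and of
double covers of the balls $B_i$ branched over $\beta_i$, called {\em necks}.
Each neck has two boundary spheres, and the chambers and necks are glued along
spheres in the pattern of a tree. The {\em branches} at a chamber are the
closures of the components of its complement; there is one for each $i\in I$.
By the Mayer--Vietoris sequence, $\Sigma$ and all branches have trivial first
rational homology. So disjoint oriented closed curves in $\Sigma$ have a
rational linking number, which is zero if one of the spheres separates them.

\begin{lemma}\label{lem:canonical}
The cover $\Sigma$ does not depend on the choice of the balls $B_i$.
\end{lemma}

\begin{proof}
Let $\psi'$ come from another choice. By the Kurosh subgroup theorem,
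$\psi'(\pi_i)$ is a free product of copies of $\ZZ_2$ and $\ZZ$. Its
abelianization is generated by the image of a meridian of $\beta_i$, and this
image has order two in $\psi'(\pi_i)$. Therefore $\psi'(\pi_i)\cong\ZZ_2$, and
$\psi'$ kills the unique subgroup of index two in $\pi_i$. These subgroups
normally generate $\ker\psi$, so $\ker\psi\subseteq\ker\psi'$. The other
inclusion is symmetric.
\qed\end{proof}

Fix a chamber, and let $\gamma$ be a closed curve in $\Sigma$ which meets it
and is transverse to its boundary. A {\em shortcut} of $\gamma$ is a closed
curve in $S^3$ obtained by projecting the part of $\gamma$ in the chamber to
$Q$, and replacing each excursion into the $i$-th branch by any arc in $B_i$
with the corresponding ends.

\begin{lemma}\label{lem:shortcut}
If two such curves are disjoint and no branch meets both, then their shortcuts
have the same linking number as the curves themselves.
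\end{lemma}

\begin{proof}
Replace each excursion by a path in the sphere bounding its branch. This
changes the curve by a cycle which bounds rationally in that branch, and the
other curve avoids the branch. So the linking number is preserved. In the same
way, replace the arcs of the shortcuts by the corresponding paths in the
spheres $\partial B_i$. Both pairs have now become the same pair of cycles in
$Q$. Since $H_1(Q)=0$, their linking number can be computed within~$Q$.
\qed\end{proof}

\begin{proof}[of Theorem~\ref{thm:transfer}]
Let $D$ be a diagram of $K$ with at most $\kappa N^2$ crossings, apply
Lemma~\ref{lem:short}, and put $\varepsilon=1/(10(\kappa+1))$.

\smallskip\noindent{\em Step 1: choosing anchors.}
Take a maximal family of anchors $A_i$, $i\in I$, at most one from each box,
such that the curves $\beta_i=\beta_{A_i}$ have pairwise disjoint supports of
size at most $\ell$. At most $C\kappa N^2/\ell$ curves $\beta_A$ have a support
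larger than $\ell$, and at most $C\ell Nw$ have a support meeting a chosen
one. All $M$ curves of an unrepresented box are of these two kinds. So the
number of unrepresented boxes is at most
$$\frac{C\kappa N^2/\ell+C\ell Nw}{M}\le\frac{C(\kappa+w)N}{t}
 \le\varepsilon N-1.$$
Consequently, the set $I_a=\{i\in I:A_i\subset V_a\}$ satisfies
\begin{equation}\label{eq:many}
|I_a|\ge(1-\varepsilon)Nw_a>4\ell.
\end{equation}

\noindent{\em Step 2: linked lifts.}
Form the cover $\Sigma$ for $\beta=\bigcup_i\beta_i$, using the balls $A_i$.
Each of the two strands of $K$ in $A_i$, closed up along $\partial A_i$, has odd
linking number with $\beta_i$. Hence each lift of such a strand joins the two
boundary spheres of a neck.

Outside the balls, $K$ consists of the arcs $K_{A_i}$ and of the remaining,
{\em outer} arcs. Follow a lift of $K$ from an outer arc. It crosses a neck,
runs along a copy of some $K_{A_i}$, and returns through the same neck. So
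every lift is a closed curve with all its outer arcs in one chamber, its
{\em home}, and every chamber is the home of exactly one lift.

Fix a chamber, and let $\tilde K_i$ be the lift whose home is the neighbouring
chamber in the $i$-th branch. This lift meets the fixed chamber in a copy of
$K_{A_i}$, and otherwise lies in the $i$-th branch. By
Lemma~\ref{lem:shortcut},
\begin{equation}\label{eq:linked}
\lk(\tilde K_i,\tilde K_j)=\pm\lk(L_a,L_b)
\qquad(i\in I_a,\ j\in I_b,\ a\ne b).
\end{equation}

\noindent{\em Step 3: balls adapted to the diagram.}
Take the open quadrilaterals of the support of $\beta_i$, together with the
open sides between them. Their union is connected and contains the projection
of $\beta_i$. Shrinking it slightly, we get a compact connected surface $U_i$
which contains that projection in its interior and whose boundary crosses $D$
at most $4\ell$ times. The surfaces $U_i$ are pairwise disjoint.

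Regard $S^2$ as a plane with one corner at infinity, and let $\hat U_i$ be the
disc obtained by filling the holes of $U_i$. Choose $h$ with
$K\cup\beta\subset S^2\times(-h,h)$. Choose numbers $h_i>h$ which differ
pairwise by more than $1$, such that $h_i<h_j$ whenever
$\hat U_i\subsetneq\hat U_j$. The sets
$$B_i=(U_i\times[-h_i,h])\ \cup\ (\hat U_i\times[-h_i-1,-h_i])$$
are pairwise disjoint balls. The ball $B_i$ contains $\beta_i$ and exactly the
part of $K$ over $U_i$. By Lemma~\ref{lem:canonical}, these balls decompose the
same cover $\Sigma$. From now on, chambers, necks and spheres refer to this
second decomposition. Each sphere meets the preimage of $K$ in at most $4\ell$
points, and so it meets at most $2\ell$ lifts.

\smallskip\noindent{\em Step 4: a central chamber.}
Consider any sphere. By \eqref{eq:many}, every $I_a$ has a lift which misses
it. By \eqref{eq:linked} and the connectivity of $\Lambda$, all the lifts
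$\tilde K_i$ missing the sphere lie on the same side. Direct the corresponding
edge of the tree towards that side. The lifts lie in a finite subtree, and all
edges outside this subtree point towards it. Hence the tree has a sink.

If the sink were a neck, then by \eqref{eq:many} some lift would miss both of
its spheres and lie inside it. Then $K\subset B_i$ for some $i$, which is
impossible since $\lk(K,\beta_j)\ne0$ for $j\ne i$. So the sink is a chamber.
Every $\tilde K_i$ meets this chamber, and each of its branches meets at most
$2\ell$ of these lifts.

\smallskip\noindent{\em Step 5: sampling.}
For each $a$, choose $i(a)\in I_a$ uniformly and independently. Call the
choice {\em good} if no branch at the central chamber meets two chosen lifts.
There are at most $Nw$ branches, so the choice is bad with probability at most
$$Nw\cdot\frac{2\ell^2}{(1-\varepsilon)^2N^2}\le\frac{4w}{t}\le\varepsilon.$$
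For a good choice, take shortcuts of the chosen lifts with the new arcs inside
the connected sets $U_i\times[-h,h]$, and project them to $S^2$. By
\eqref{eq:linked} and Lemma~\ref{lem:shortcut}, the shortcuts are linked along
the edges of $\Lambda$. So their projections form a shadow of $L$.

No $U_i$ meets two curves of this shadow. Every crossing of two different
curves is therefore a crossing of $D$ outside $\bigcup_iU_i$. The two strands
at such a crossing of $D$ determine, in the central chamber, two fixed lifts.
If these are indexed in $I_a$ and $I_b$ with $a\ne b$, then both are chosen
with probability at most $1/((1-\varepsilon)^2N^2w_aw_b)$, and the crossing
then costs $w_aw_b$. Otherwise it costs nothing. Hence some good choice has
cost at most $\kappa/(1-\varepsilon)^3<\kappa+1$. Costs are integers, so
$\sh(L)\le\kappa$.
\qed\end{proof}

\section{Cuts in a Three-page Book}\label{sec:book}

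Indices in this section are taken modulo $3$. In the plane $z=0$, the
{\em floor}, take three rays $r_0,r_1,r_2$ from the origin which divide it into
sectors $S_0,S_1,S_2$ of angles less than $\pi$, with $r_i$ between $S_i$ and
$S_{i+1}$. The $i$-th {\em page} is $r_i\times(0,\infty)$, and the positive
$z$-axis is the {\em spine}. A vertex in a page can be pushed over either of
the two adjacent sectors by an arbitrarily small motion. This is how one knot
type will accommodate all the cuts of a graph.

Throughout, $G_0$ is a $d$-monotone graph with $m$ edges and no isolated
vertices. The next lemma is a variant of the three-stack subdivisions of
Dujmovi\'c and Wood~\cite{DW}.

\begin{lemma}\label{lem:book}
In polynomial time one can replace each edge of $G_0$ by a path of odd length
less than $4d$, and embed the resulting graph $G_1$ in the three pages as
follows. No vertex is on the spine, and each edge consists of two straight
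segments in different pages, which meet at a {\em bend} on the spine.
\end{lemma}

\begin{proof}
Make a token for the tail and for the head of every edge. Put the tokens on
stack $0$ in the order of their vertices, with the smallest at the bottom. For
$j=1,\dots,d$ perform two passes. In the first, empty stack $0$, moving the
tails of class $j$ to stack $1$ and all other tokens to stack $2$. In the
second, empty stack $2$. A head of class $j$ is discarded together with the
top token of stack $1$, and any other token returns to stack $0$. In the
second pass both stacks are popped in increasing order, so by monotonicity
the two discarded tokens belong to the same edge.

Each move or discard becomes an edge of $G_1$, and the $s$-th one has its bend
at height $s$. Each stay of a token on stack $i$ between two operations becomes
a subdivision vertex in page $i$. The original vertices lie in page $0$. An
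edge of class $j$ thus becomes a path of length $4j-1$.

The bends adjacent to a vertex span an interval $[s,s']$ of heights. Within
one page, these intervals are disjoint or strictly nested, and those of the
original vertices are disjoint from all others. Placing each vertex at height
$(s+s')/2$ and at distance $(s'-s+1)/2$ from the spine gives an embedding.
\qed\end{proof}

Let $m_1=|E(G_1)|<4dm$. As the paths are odd, $\uncut(G_1)=\uncut(G_0)$. We
turn $G_1$ into a weighted graph $H$ with new terminals $y_0,y_1,y_2$, by a
gadget in the spirit of~\cite{CKR,DJPSY}. Every edge $uv$ of $G_1$ gets weight
$2$. Name its ends so that $u$ is in page $i$ and $v$ in page $i+1$, and add
$$uy_i,\ vy_{i+2}\ \text{ of weight }3,\qquad
  uy_{i+1},\ vy_{i+1}\ \text{ of weight }2.$$
Parallel edges to a terminal are merged by adding their weights. The total
weight of $H$ is $\mu=12m_1$. A colouring of $H$ is {\em regular} if $y_i$ has
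colour $i$ and every vertex in page $i$ has colour $i$ or $i+1$.

\begin{lemma}\label{lem:cut}
We have $\mwc(H)=6m_1+\uncut(G_0)$, and this value is attained by a regular
colouring.
\end{lemma}

\begin{proof}
Suppose that a vertex in page $i$ has colour $i+2$, and recolour it with $i$.
For each incident edge of $G_1$, this saves at least $2$ on the edges to the
terminals and loses at most $2$. So some optimal colouring is regular.

In a regular colouring, give a vertex in page $i$ the bit $0$ if its colour is
$i$, and the bit $1$ otherwise. The five edges made from $uv$ cost $6$ if both
or neither of $u,v$ have colour $i+1$, and they cost $7$ otherwise. The latter
happens exactly when $u$ and $v$ have equal bits.
\qed\end{proof}

We now add a heavy frame, following Cabello~\cite{Cab}. In the floor, let $o$
be the origin. Choose $x_i\in r_i$ so far away that $G_1$ projects into the
interior of the triangle $x_0x_1x_2$. Put $y_i$ at the midpoint of
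$x_{i-1}x_i$, and put a vertex $o'$ outside the triangle. The {\em frame} has
the twelve edges $ox_i$, $x_{i-1}y_i$, $y_ix_i$, $o'x_i$, of weight
$W\ge2\mu$. It is embedded in the floor, with the first nine edges straight.
The edges of $H$ are called {\em light}, and those ending in a terminal are
drawn straight. Since the sectors are convex, we get an embedding in space of
the union $G$ of $H$ and the frame.

To compare nearby embeddings, subdivide both segments of each edge of $G_1$ at
their midpoints, and trisect the other light edges. Each subdivision point now
belongs to the vertex next to it, and the segment between the two is a
{\em stub}. Fix a generic vector $\nu$. Choose $\eta>0$ so small that after
displacing the vertices of $G_1$, the bends and the subdivision points by at
most $\eta$ each, $G$ is still embedded, and every light edge still sweeps out
an embedded band when translated slightly along $\nu$. Give each subdivision
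point a fixed offset, much smaller than $\eta$, so that the edges at any vertex
leave it in distinct directions in the projection.

A {\em placement} displaces each vertex of $G_1$ and each bend by at most
$\eta/2$, and each subdivision point by its offset plus the displacement of its
vertex. The frame does not move. Any two placements are joined by a linear
isotopy, under which the stubs at a vertex move by a common translation.

Thicken a placement to a surface $R$, using a tiny disc at each vertex which
projects injectively, a narrow band along $\nu$ for each light edge, and a
narrow band in the floor for each frame edge. As in~\cite{dMSS}, we represent
vertices and edges by link components, which we draw on $R$:
\begin{itemize}
\item for each vertex $v$, a small {\em ring} $L_v$ of weight $2W$ in the disc
of $v$;
\item for each edge $e=uv$, a {\em loop} $L_e$ with the weight of $e$, which runs
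along both sides of the band of $e$ and clasps each of $L_u,L_v$ with two
crossings.
\end{itemize}
This is a weighted link $L$, where $\Lambda$ is the vertex--edge incidence
graph of $G$. The crossings at the clasps have total weight
$$b_0=8W(12W+\mu).$$
Let $K$ be an anchored knot over $L$ drawn on $R$, with the crossings of (K1),
the boxes and the bands all in the vertex discs. We put each band of (K3) next
to its clasp, where it passes over at most $Nw$ strands. By the isotopies
above, the knot type of $K$ does not depend on the placement.

Rescaling distances within the pages if necessary, all coordinates can be
taken rational with polynomially many bits. So a diagram of $K$ can be computed
in time polynomial in $m_1$, $W$ and $t$.

\begin{lemma}\label{lem:upper}
If $t\ge19w^2$, then $c(K)\le\big(b_0+4W\mwc(H)+33\mu^2\big)N^2$.
\end{lemma}

\begin{proof}
Take an optimal regular colouring. Move each vertex of $G_1$ by $\eta/4$,
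perpendicularly to its page, over the sector of its colour. If the ends of an
edge of $G_1$ have the same colour, move its bend over the interior of that
sector. Otherwise move the bend off the spine into the page between the two
sectors. By convexity of the sectors, a bichromatic light edge crosses the
frame exactly once in the projection, and a monochromatic one does not cross
it. Perturb the placement so that the projection is generic, and make $R$
sufficiently thin.

We count the crossings of the resulting diagram of $K$. The clasps give
$b_0N^2$. The light bands cross the frame bands in $4W\mwc(H)N^2$ crossings.
The light bands carry $2N\mu$ strands of at most four segments each, which
cross one another at most $(8N\mu)^2/2=32\mu^2N^2$ times. Finally, (K1)--(K3)
add at most $Nw+16MNw+2Nw^2\le19w^2MN\le N^2$ crossings.
\qed\end{proof}

\begin{lemma}\label{lem:lower}
We have $\sh(L)\ge b_0+4W\mwc(H)$.
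\end{lemma}

\begin{proof}
In any shadow, the pairs in $E(\Lambda)$ cost at least $b_0$. Call the rings
and the frame loops {\em heavy}. If two heavy curves meet although they are
not adjacent in $\Lambda$, they cost a further $2W^2\ge4W\mu$, and we are done.
So assume that this does not happen.

For each of the six edges $e=uv$ of the form $ox_i$ or $o'x_i$, the closed
curve $\sigma_e$ contains two non-overlapping subarcs from $\sigma_u$ to
$\sigma_v$ whose interiors avoid these two curves. Number them $1$ and $2$. For
$j=1,2$, let $\Theta_j$ be the union of the six arcs numbered $j$ and the five
curves of $o,o',x_0,x_1,x_2$. The curves of the vertices of $H$ avoid
$\Theta_j$.

The curves of the three terminals lie in different components of
$S^2-\Theta_j$. Indeed, following the frame loops at $y_i$, we reach the curves
of $x_{i-1}$ and $x_i$ from within the component containing $\sigma_{y_i}$. A
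component containing two terminals would thus contain a tree attached to the
curves of all of $x_0,x_1,x_2$. Together with $\Theta_j$, this tree would give a
plane graph with a $K_{3,3}$ minor.

Let $F_j$ be the set of light edges whose ends have their curves in different
components of $S^2-\Theta_j$. By the above, $F_j$ has weight at least
$\mwc(H)$. If the curve of a light edge $e$ meets one of the five ring curves,
this costs at least $4Ww_e$. Otherwise, for each $j$ with $e\in F_j$, it crosses
the arcs numbered $j$ at least twice, at a cost of $2Ww_e$. In both cases $e$
pays at least $2Ww_e$ for each set $F_j$ containing it. None of these crossings
was counted in $b_0$, and the bound follows.
\qed\end{proof}

\section{Reduction from Gap Satisfiability: Proof of
Theorem~\ref{thm:main}}\label{sec:pcp}

The frame costs about $W^2$, and $W$ must be large compared to $m_1$ to make
the crossings among light edges negligible. To get a constant gap we therefore
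need $m_1=O(m)$, that is, hard instances with $d$ constant.

\begin{theorem}\label{thm:monotone}
There are constants $d$ and $\delta\in(0,1)$ such that, given a $d$-monotone
graph $G_0$ with $m$ edges and an integer $u\le m$, it is NP-hard to
distinguish $\uncut(G_0)\le u$ from $\uncut(G_0)\ge u+\delta m$.
\end{theorem}

\begin{proof}
Translations of $\ZZ^\rho$ preserve the lexicographic order. We first encode a
formula so that all tests are invariant under translation, using polynomial
encodings as in~\cite{BFLS}. Then we apply the expander replacement
of~\cite{PY}, whose compatibility with monotone maps was exploited by Dvir and
Wigderson~\cite{DvW}. Let $\Phi$ be a formula from Theorem~\ref{thm:PCP} with
$n$ variables, where $n$ is large.

\smallskip\noindent{\em Step 1: reading a variable along a line.}
Put $h=\lceil\log n\rceil$, $r=\lceil\log n/\log h\rceil$ and $\Delta=r(h-1)$,
and take a prime $q$ with $2rh\le q\le4rh$. Give the variables distinct points
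$p_i\in\{1\}\times\{0,\dots,h-1\}^r\subset\FF_q^{r+1}$. For every assignment
$a$, interpolation and homogenization yield a form $f$ of degree $\Delta$ with
$f(p_i)=a_i$. For every $x$, the polynomial $s\mapsto f(x+sp_i)$ has degree at
most $\Delta$, and its coefficient at $s^\Delta$ is $a_i$.

Let $E$ encode the elements of $\FF_q$ by Hadamard codewords of length at most
$2q$. A {\em line codeword} is a word $(E(\varphi(s)))_{s\in\FF_q}$ with
$\deg\varphi\le\Delta$, and its {\em value} is the coefficient of $\varphi$ at
$s^\Delta$. Distinct line codewords have relative distance more than $1/4$.

For a clause $e$, consider the circuit that accepts three line codewords whose
values are in $\{0,1\}$ and satisfy $e$. Theorem~\ref{thm:tester} turns it into
tests indexed by $\tau$. Only eight different circuits occur, so by repeating
the lists we may assume that all clauses have the same number of tests. The
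lists and the auxiliary words have length $(\log n)^{O(1)}$.

\smallskip\noindent{\em Step 2: reading a bit by differences.}
Put $g=\lceil\sqrt{\log n}\,\rceil$. For a suitable constant $b\ge1$, the
positions of a Hadamard codeword, or of an auxiliary word, can be indexed by
distinct $b$-element sets $S\subseteq\{1,\dots,g\}$. Encode such a word
$\omega$ by the function
$\hat\omega(y)=\sum_S\omega_S\prod_{j\in S}y_j \bmod 2$ on $\ZZ^g$. Put
$$\partial_S\hat\omega(y)=\sum_{S'\subseteq S}\hat\omega(y+\mathbf 1_{S'})
  \bmod 2.$$
This operator sends the monomial of $S$ to $1$ and kills the other monomials.
Hence $\partial_S\hat\omega(y)=\omega_S$ for every $y$.

Let $\rho=r+1+g$, and write points of $\ZZ^\rho$ as $z=(x,y)$. Our unknowns are
Boolean tables on $\ZZ^\rho$: one table $T_0$, and one table $T_e$ for each
clause. At a point $z$ they determine the words
$$Y_i(z)=\big(\partial_ST_0(x+(sp_i\bmod q),\,y)\big)_{s,S},\qquad
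  \Pi_e(z)=\big(\partial_ST_e(x,y)\big)_S,$$
where $\partial_S$ acts on $y$. For $\theta=(e,\tau)$, the {\em test
$(\theta,z)$} applies the $\tau$-th test of $e$ to the words $Y_i(z)$ of the
three variables of $e$, with the auxiliary word $\Pi_e(z)$. These tests have the
following properties.
\begin{enumerate}[(T1)]
\item The test $(\theta,z)$ reads at most $q_1=2^bq_0$ entries $T_0(z+v)$ or
$T_e(z+v)$. The predicate and the offsets $v\in[0,q)^\rho$ depend only on
$\theta$. Complementing all the entries read does not change the outcome,
since $2^b$ is even.
\item If $\Phi$ is satisfiable, some tables pass all the tests. Indeed, take
$f$ for a satisfying assignment, let $T_0(x,\cdot)$ encode $E(f(x\bmod q))$,
and let $T_e(x,\cdot)$ encode a correct auxiliary word.
\item In the other case of Theorem~\ref{thm:PCP}, for all tables and every $z$,
at least a $\delta_0\delta_1$ fraction of the tests $(\theta,z)$ fail.
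\end{enumerate}
To see (T3), fix $z$. Let $a_i$ be the value of a line codeword nearest to
$Y_i(z)$, or $0$ if this value is not Boolean. The assignment $a$ violates a
$\delta_0$ fraction of the clauses. Take a violated clause and any triple
accepted by its circuit. One word of the triple differs from the chosen nearest
codeword, so its relative distance from the corresponding $Y_i(z)$ is at least
$1/8$. Thus the input is at distance at least $1/24$ from all accepted inputs,
and Theorem~\ref{thm:tester} applies.

We keep only the tests with $z$ in the integer box $Z=[0,\rho q)^\rho$. They
read entries in $Z^+=[0,(\rho+1)q)^\rho$. We have $|Z^+|\le3|Z|$, and
$|Z^+|=n^{O(1)}$ because $\rho=O(\log n/\log\log n)$.

\smallskip\noindent{\em Step 3: private copies.}
Order the pairs $\theta=(e,\tau)$ lexicographically, and let $n_1$ be their
number. Each $\theta$ gets its own variables $(\theta,0,z)$ and $(\theta,1,z)$,
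$z\in Z^+$, as copies of $T_0(z)$ and $T_e(z)$. The tests $(\theta,z)$ now read
these copies. Place an expander from Theorem~\ref{thm:BY} on the set of all
$\theta$, and require $(\theta,0,z)=(\theta',0,z)$ for each of its edges
$\theta\theta'$ and each $z$. For each clause $e$, do the same for the variables
$(\theta,1,z)$, with an expander on the pairs $(e,\tau)$. There are $O(n_1|Z|)$
constraints in all, and they can all be satisfied in case (T2).

In case (T3), take any assignment of the copies, define the tables by majority,
and let $X$ be the number of copies that differ from the majority. At least
$c_0X$ equalities fail. Each copy is read by at most $q_1$ tests, so at least
$\delta_0\delta_1n_1|Z|-q_1X$ tests fail. Whatever $X$ is, at least
$(c_0\delta_0\delta_1/q_1)\,n_1|Z|$ constraints are violated.

Order the variables lexicographically. Group the tests by their predicate,
regarded as a predicate of distinct variables. Group the equalities by the
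middle coordinate and the class of the expander edge. This gives a bounded
number of families. When a family is ordered by $(\theta,z)$, the $j$-th
variable of its constraints is strictly increasing, for every $j$.

\smallskip\noindent{\em Step 4: passing to cuts.}
Every predicate is invariant under complementation. So it is a conjunction of
not-all-equal clauses on literals, one for each forbidden assignment. Split
long clauses into clauses of length three using auxiliary variables, as usual.
Represent a negation by an edge to a new vertex, a clause of length two by an
edge, and a clause of length three by a triangle. We get a gadget of bounded
size. Minimized over its auxiliary vertices, its number of monochromatic edges
equals the number of these triangles if the predicate holds, and is larger
otherwise.

Let $G_0$ be the union of the gadgets, and let $u$ be the total number of their
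triangles. For each family and each auxiliary vertex of its gadget, append the
copies of that vertex to the vertex order, in the order of the family. The
copies of one gadget edge within one family then form a strictly increasing
partial map. So $G_0$ is $d$-monotone for a constant $d$. Since $m=O(n_1|Z|)$,
Step~3 gives the required gap.
\qed\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
Let $(G_0,u)$ be an instance from Theorem~\ref{thm:monotone}, with isolated
vertices removed. Apply the construction of Section~\ref{sec:book} with
$W=P\mu$, where $P=\lceil1000d/\delta\rceil$ is a constant. Put
$$\kappa_0=b_0+4W(6m_1+u),\qquad\kappa=\kappa_0+80\mu^2,\qquad
  k=(\kappa_0+33\mu^2)N^2,$$
and take $t=100C(\kappa+1)^2w^2$. All these numbers are polynomial in $m$, so
the reduction takes polynomial time.

If $\uncut(G_0)\le u$, then $c(K)\le k$ by Lemmas~\ref{lem:cut}
and~\ref{lem:upper}. Suppose that $\uncut(G_0)\ge u+\delta m$. As
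$\mu\le48dm$, we have $4W\delta m\ge4000d\mu m>80\mu^2$. Hence
$\sh(L)>\kappa$ by Lemmas~\ref{lem:cut} and~\ref{lem:lower}, and
$c(K)>\kappa N^2$ by Theorem~\ref{thm:transfer}. Finally,
$$\kappa_0+33\mu^2\le96W^2+12W\mu+33\mu^2\le100P^2\mu^2,$$
so $\kappa N^2\ge\big(1+47/(100P^2)\big)k$. We may take
$\varepsilon_0=1/(3P^2)$.
\qed\end{proof}

\section{Conclusions}\label{sec:concl}

Adding split unknots does not change the crossing number, which gives the
following consequence.

\begin{corollary}
For every fixed $j\ge1$, it is NP-hard to approximate the crossing number of a
$j$-component link within the factor $1+\varepsilon_0$.
\end{corollary}

Theorem~\ref{thm:monotone} may be useful elsewhere. The forward edges of a
monotone class form a queue, and so do its backward edges. Thus {\sc Max Cut}
has no polynomial-time approximation scheme on graphs of bounded queue number,
even with a layout given, unless $\mathrm P=\mathrm{NP}$.

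Our constant $\varepsilon_0$ is very small, and the frame prevents this
reduction from giving a large one. We leave open whether the crossing number of
a knot can be approximated within any constant factor. Moreover, our knots are
satellites, and Lemma~\ref{lem:short} depends on their essential tori. It would
be interesting to know whether the same gap holds for hyperbolic knots.

\end{document}
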